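# Aronson–Bénilan estimates and free boundary regularity for the porous medium equation with fractional pressure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $\partial_t\rho=\operatorname{div}(\rho\nabla p)$ with $p=(-\Delta)^{-s}\rho$ and $0<s<1$. Although this equation has no comparison principle for densities, we prove the sharp Aronson–Bénilan estimate $\Delta p\ge -d/((d+2-2s)t)$. It holds for every $s$ when $d=1$, and for $s\le 1/(2+\lceil d/2\rceil)$ when $d\ge2$.

We use it to settle the regularity problem for the free boundary in dimension one, for every $s$ and arbitrary bounded, compactly supported data. Every interface is $C^1$ until it meets another one. After a waiting time it is $C^2$, and the density is $\operatorname{dist}^{1-s}$ times a positive function which is $C^\infty$ in space. If the initial support is an interval on which the datum is nowhere too flat, the interfaces are $C^\infty$ for all positive times. The $C^{1-s}$ bound always breaks down when two regular interfaces collide.

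## 1 Introduction

We consider nonnegative solutions of

$$\partial_t\rho=\operatorname{div}(\rho\nabla p),\qquad p=(-\Delta)^{-s}\rho\qquad\text{in }(0,\infty)\times\mathbb R^d.\tag{FP}$$

Here $0<s<1$, and the datum $\rho_0$ is bounded and compactly supported, with mass $M>0$. The model was proposed by Caffarelli and Vázquez [9]. In dimension one it describes dislocations, and Biler, Karch and Monneau [6] proved that the equation for the primitive of $\rho$ has a unique viscosity solution. Its derivative is what we call *the solution* when $d=1$.

Existence of weak solutions, finite propagation and smoothing are known [5, 9, 20]. So is Hölder continuity with an unspecified exponent [8, 11]. The large-time behaviour [6, 10, 12] is described by Barenblatt solutions, whose profiles are multiples of $(R^2-|x|^2)_+^{1-s}$. The regularity of the free boundary and the optimal regularity of solutions are among the open problems listed by Vázquez [23].

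For the local equation, $s=0$, both questions are approached through one inequality.

- Aronson and Bénilan [1] proved $\Delta p\ge-\frac{d}{(d+2)t}$.
- In dimension one, this leads to interfaces which are $C^1$ [7], and in fact $C^\infty$ [3, 18], after their waiting time.

Elbar, Fernández-Jiménez and Santambrogio [16] recently obtained such an inequality for the Keller–Segel system. They follow the minimum of the Laplacian of a pressure which includes the nonlocal potential. They then use the one-sided bound available at that minimum to control the singular integrals in the equation. We apply this idea to (FP), where the whole pressure is nonlocal.

### 1.1 Main results

**Theorem 1.1 (Aronson–Bénilan estimate).** *The inequality*

$$\Delta p\ge-\frac{d}{(d+2-2s)\,t}$$

*holds in the sense of distributions in the following cases.*

*i) Dimension one: $0<s<1$ and $\rho$ is the solution of (FP).*

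*ii) Higher dimensions: $d\ge2$, $0<s\le 1/(2+\lceil d/2\rceil)$, and $\rho$ is any vanishing viscosity solution, as constructed in Section 8.*

The constant is sharp, since the Barenblatt solutions give equality on their support.

Let now $d=1$. A *gap* is a connected component of $\mathbb R\setminus\operatorname{supp}\rho(t)$. We follow a gap in time through the mass lying on its left. We will see that each gap exists on a time interval $[0,T)$, with $T<\infty$ exactly for the bounded ones. An *interface* is a finite endpoint $\zeta(t)$ of a gap. By reflection we may assume that the gap lies on its left.

**Theorem 1.2 (Regularity of the free boundary).** *Let $d=1$, $0<s<1$, and let $\zeta$ be an interface. There is $t_*\in[0,T]$ such that the following hold.*

*i) All times. We have $\zeta\in C^1(0,T)$ and $\zeta'=-p_x(t,\zeta)$. Moreover $\rho(t,\zeta+y)\le C|y|^{1-s}$, locally uniformly in $t\in(0,T)$.*

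*ii) Waiting phase. For $0\le t<t_*$ and all $r>0$,*

$$\int_0^r\rho(t,\zeta(t)+y)\,dy\le C_s\frac{r^{3-2s}}{t_*-t}.$$

*In particular $t_*<\infty$.*

*iii) Regular phase. We have $\zeta\in C^2(t_*,T)$. For $t_*<t<T$ and small $y\ge0$,*

$$\rho(t,\zeta(t)+y)=y^{1-s}\,\Theta(t,y),\qquad\Theta>0.$$

*All the $y$-derivatives of $\Theta$ and of $p_x(t,\zeta(t)+y)$ exist and are continuous in $(t,y)$ up to $y=0$.*

The word "waiting" refers to the profile. The interface itself may move during that phase, since distant mass pushes it.

**Theorem 1.3 (Global smoothness and collisions).** *Let $d=1$ and $0<s<1$.*

*i) One interval. Suppose that $\operatorname{supp}\rho_0$ is an interval and that, at each of its points,*

$$\limsup_{r\to0}r^{2s-3}\int_{x-r}^{x+r}\rho_0=\infty.$$

*Then the interfaces $\zeta_-<\zeta_+$ belong to $C^\infty(0,\infty)$. The quotient $\rho/[(x-\zeta_-)(\zeta_+-x)]^{1-s}$ is positive and $C^\infty$ in $(t,x)$ on $\{t>0,\ \zeta_-\le x\le\zeta_+\}$.*

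*ii) Collisions. Suppose that both endpoints of a bounded gap satisfy $t_*<T$. Then $\limsup_{t\uparrow T}\|\rho(t)\|_{C^{1-s}}=\infty$.*

Part ii) applies, for example, to the indicator function of two separated intervals. Hence the regularity of the Barenblatt profile is optimal at an interface, but for no $s$ is it a bound valid for all solutions and all positive times.

### 1.2 Comparison with the literature

**Earlier results.** When $d=1$ and $s=1/2$, (FP) reduces to the complex Burgers equation. In that case Biane's analysis of free convolution [4] gives a detailed description, including $C^{1/3}$ regularity. For other $s$ we know of no published Aronson–Bénilan estimate, nor of a free boundary theory for general data. In dimension $d\ge2$ the Hessian of the Riesz kernel is indefinite, which is the obstruction to the Bakry–Émery method found in [12]. Section 3 overcomes the analogous difficulty by subtracting an osculating Barenblatt profile.

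**Borrowed ideas.** Besides the strategy of [16], we use the following.

- Bounding successive derivatives by barriers which are singular at the interface comes from [3].
- Theorem 1.2 ii) is the analogue of the waiting time bounds in [2].
- Lemma 5.2 is a nonlocal growth lemma in the style of [22].
- Lemma 6.2 uses a nonlinear maximum principle in the style of [13].

**What remains open.** We do not know whether Theorem 1.1 ii) holds for larger $s$. We do not treat the free boundary for $d\ge2$, and we do not determine the Hölder exponent at a collision.

### 1.3 Notation and known facts

Set

$$a=1-s,\qquad\alpha=2a,\qquad N=d+\alpha,\qquad L=(-\Delta)^a,\qquad v=-\nabla p.$$

With the usual constant $c_*>0$,

$$Lf(x)=c_*\,\mathrm{p.v.}\!\int\frac{f(x)-f(x+z)}{|z|^N}\,dz,\qquad v(x)=-\frac{c_*}{\alpha}\,\mathrm{p.v.}\!\int\frac{z\,\rho(x+z)}{|z|^N}\,dz.$$

The second formula defines $p_x$ when $d=1$ and $s\ge1/2$. We have $\operatorname{div}v=L\rho$, and $\partial_tv=-L(\rho v)$ if $d=1$. Constants $C_s$ depend only on $s$. We use three known facts.

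**(F1)** [5, 15] The function $L(R^2-|x|^2)_+^a$ is locally integrable. In the ball it equals a positive constant independent of $R$, and outside it is negative.

**(F2)** [19] On the line, $Ly_+^a=0$ for $y>0$. If $\rho$ is smooth and bounded and $L\rho\le\lambda$, the maximum principle and (F1) give, for $0<y<r$,

$$\rho(y)\le\frac{\sin\pi a}{\pi}\int_{\mathbb R\setminus(0,r)}\frac{y^a(r-y)^a\,\rho(w)}{|w|^a|w-r|^a|w-y|}\,dw+C_s\lambda\,y^a(r-y)^a.$$

The kernel in this integral has mass one.

**(F3)** [17] If $f\in H^a(\mathbb R)$ is supported in $[0,1]$ and $Lf|_{(0,1)}\in C^\infty[0,1]$, then $f\in(y(1-y))^aC^\infty[0,1]$. The operator $L$ is a homeomorphism from this space onto $C^\infty[0,1]$.

### 1.4 Structure of the paper

Section 2 derives the differential inequality for $\Delta p$, and Section 3 determines the sign of its nonlocal term. Sections 4–6 concern $d=1$ and give upper bounds, lower bounds and derivative bounds. Section 7 proves Theorems 1.2 and 1.3. Section 8 justifies the approximations and completes the proof of Theorem 1.1.

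## 2 The Laplacian of the pressure at its minimum

Define

$$\mathcal B(\rho,\phi)=\mathrm{p.v.}\!\int\rho(z)\,\frac{z\cdot\nabla\phi(z)}{|z|^{N+2}}\,dz.$$

**Proposition 2.1.** *Let $\rho$ be a smooth solution of $\partial_t\rho+\operatorname{div}(\rho v)=\varepsilon\Delta\rho$, with $\varepsilon\ge0$. Suppose that at some time $L\rho$ attains its maximum $\lambda>0$ at the origin. Define $\phi$ by*

$$\nabla\phi(z)=\frac\lambda dz-(v(z)-v(0)).$$

*Then, at that point,*

$$\partial_tL\rho\le-\frac Nd\lambda^2-c_*N\,\mathcal B(\rho,\phi).$$

*Proof.* Since $\Delta\phi=\lambda-L\rho$, we have

$$\Delta\phi\ge0,\qquad\Delta\phi(0)=0,\qquad\nabla\phi(0)=0.\tag{2.1}$$

At the origin $\nabla L\rho=0$ and $\Delta L\rho\le0$. Therefore

$$\partial_tL\rho\le-L\operatorname{div}\big(\rho(v-v(0))\big)=-\frac\lambda dL\operatorname{div}(z\rho)+L\operatorname{div}(\rho\nabla\phi).$$

By homogeneity, $L\operatorname{div}(z\rho)(0)=NL\rho(0)$. The function $\operatorname{div}(\rho\nabla\phi)$ vanishes at the origin, so the last term equals $-c_*\,\mathrm{p.v.}\int|z|^{-N}\operatorname{div}(\rho\nabla\phi)$. Integrate by parts on $\{|z|>r\}$. The boundary term is a multiple of $r^{-N}\int_{|z|<r}\operatorname{div}(\rho\nabla\phi)=O(r^{2-\alpha})$, and the limit is $-c_*N\mathcal B(\rho,\phi)$. ∎

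## 3 The sign of the nonlocal term

**Proposition 3.1.** *In Proposition 2.1, suppose that $\rho\ge0$ and that $(d,s)$ is as in Theorem 1.1. If $d\ge2$, suppose also that $\rho\in L^1\cap H^k$ for all $k$. Then $\mathcal B(\rho,\phi)\ge0$.*

For $d=1$ this is immediate, because (2.1) gives $z\phi'(z)\ge0$. For $d\ge2$ the integrand has no sign, and we need two lemmas. The first treats Barenblatt weights.

**Lemma 3.2.** *Let $B(z)=(1+b\cdot z-\gamma|z|^2)_+^a$ with $\gamma>0$. If $\phi$ is smooth and satisfies (2.1), then $\mathcal B(B,\phi)\ge0$.*

*Proof. Step 1: Balls.* We claim that every open ball $\Omega\ni0$ has a kernel $J\ge0$ such that

$$\mathrm{p.v.}\!\int_\Omega\frac{z\cdot\nabla\phi}{|z|^{d+2}}=\int_\Omega J\Delta\phi.\tag{3.1}$$

Use coordinates $y$ in which $\Omega$ is the unit ball and the pole is $x$. Put $f=\Delta\phi$. Since $f(x)=0$, an integration by parts shows that $d$ times the left side equals

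$$\int_\Omega\frac f{|x-y|^d}-\int_{\partial\Omega}\frac{y\cdot\nabla\phi}{|x-y|^d}.$$

The function $y\cdot\nabla\phi$ vanishes at $x$, and its Laplacian is $y\cdot\nabla f+2f$. Let $G$ be the Green function of the ball, and write $[x,y]^2=|x-y|^2+(1-|x|^2)(1-|y|^2)$. Green's representation gives

$$\begin{aligned}(1-|x|^2)\int_{\partial\Omega}\frac{y\cdot\nabla\phi}{|x-y|^d}&=|\mathbb S^{d-1}|\int_\Omega f\,\big((2-d)G-y\cdot\nabla_yG\big)\\&=\int_\Omega f\left(\frac{x\cdot y-|x|^2}{|x-y|^d}+\frac{1-x\cdot y}{[x,y]^d}\right).\end{aligned}$$

Hence (3.1) holds with

$$J=\frac{1-x\cdot y}{d(1-|x|^2)}\left(\frac1{|x-y|^d}-\frac1{[x,y]^d}\right)\ge0.$$

*Step 2: Superposition.* The sets $\Omega_\tau=\{(\gamma+\tau)|z|^2-b\cdot z<1\}$ are balls containing the origin, and

$$|z|^{-\alpha}B=\int_0^\infty a\tau^{a-1}\mathbf 1_{\Omega_\tau}\,d\tau.$$

By (2.1), $\nabla\Delta\phi(0)=0$. So the cubic Taylor polynomial $\phi_0$ of $\phi$ is harmonic. For $\phi-\phi_0=O(|z|^4)$ all integrals converge absolutely, and (3.1) gives $\mathcal B(B,\phi-\phi_0)\ge0$.

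For $\phi_0$, let $I_r(\tau)$ be the integral of $|z|^{-d-2}z\cdot\nabla\phi_0$ over $\Omega_\tau\cap\{|z|>r\}$. The spherical means of $z\cdot\nabla\phi_0$ vanish. By (3.1), $I_r(\tau)=0$ unless $\partial\Omega_\tau$ meets $\{|z|=r\}$. In that case $\tau=r^{-2}+O(r^{-1})$ and $\Omega_\tau\subset\{|z|<r+Cr^2\}$, so $|I_r(\tau)|\le Cr$. Thus $\int\tau^{a-1}|I_r|\,d\tau=O(r^{2-\alpha})$, and $\mathcal B(B,\phi_0)=0$. ∎

The second lemma is the only place where $s$ is restricted.

**Lemma 3.3.** *Let $d\ge2$, $n=2+\lceil d/2\rceil$ and $ns\le1$. Let $\sigma\in L^1\cap C^a$ tend to zero at infinity, be smooth near the origin, and satisfy $\sigma=O(|z|^2)$. Let $h$ be $(-\Delta)^{-s}\sigma$ minus its affine Taylor polynomial at the origin. Then $\mathcal B(\sigma,h)\ge0$.*

*Proof. Step 1: Reduction.* The quadratic form $\mathcal B(\sigma,h)$ is continuous for the norm $\int|\sigma||z|^{-N}+\sup|\nabla h|/|z|$. Cutting off $\sigma$ in $\{|z|<r\}$ changes it by $O(r^{2s})$ in this norm. The remaining function can be approximated in $L^1\cap C^{a'}$, with $1-2s<a'<a$, by smooth compactly supported functions vanishing near the origin. This again gives convergence in the norm.

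So we may take $\sigma\in C_c^\infty(\mathbb R^d\setminus\{0\})$. Spherical harmonics diagonalize the form. We may therefore take $\sigma=\sigma_l(r)Y_l$ and $h=h_l(r)Y_l$, where $Y_l$ is a normalized real spherical harmonic of degree $l$.

*Step 2: Mellin transform.* Put $\tilde\sigma(\nu)=\int_0^\infty\sigma_l\,r^{2s-\nu}\,dr/r$. This function is entire and decays rapidly on vertical lines. By the Mellin formula for Riesz potentials [15, Proposition 2],

$$\int_0^\infty h_l\,r^{-\nu}\frac{dr}r=G_l(\nu)\tilde\sigma(\nu),\qquad G_l(\nu)=4^{-s}\frac{\Gamma(\frac{l+d+\nu}2-s)\,\Gamma(\frac{l-\nu}2)}{\Gamma(\frac{l+d+\nu}2)\,\Gamma(\frac{l-\nu}2+s)}.$$

For the potential itself this formula holds on $2s-d<\operatorname{Re}\nu<0$. Subtracting the affine part continues it to $1<\operatorname{Re}\nu<2$. On a vertical line in the latter strip,

$$\mathcal B(\sigma,h)=\frac1{2\pi i}\int\nu G_l(\nu)\,\tilde\sigma(\nu)\,\tilde\sigma(4-\nu)\,d\nu.$$

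Move the line to $\operatorname{Re}\nu=2$, where $\tilde\sigma(\nu)\tilde\sigma(4-\nu)=|\tilde\sigma(\nu)|^2$. The only pole met is $\nu=2$, for $l\in\{0,2\}$. There $\nu G_l\sim C/(2-\nu)$ with $C>0$, so the indentation contributes $\frac C2\tilde\sigma(2)^2\ge0$. It remains to prove $\operatorname{Re}(\nu G_l)\ge0$ for $\nu=2+2iy$ with $y>0$.

*Step 3: The argument of the symbol.* Set

$$F(x)=\operatorname{Im}\frac{\Gamma'}\Gamma(x+iy)=\sum_{j\ge0}\frac y{(x+j)^2+y^2},\qquad q=\frac l2-1,\qquad D=\frac d2+2-s\in[1,n].$$

An argument of $\nu G_l(\nu)$ is $\arctan y+\vartheta$, where

$$\vartheta=\int_q^{q+s}\big(F(x)-F(x+D)\big)\,dx.$$

The function $F$ decreases on $[0,\infty)$, and $F(x)\ge F(x+1)$ for all $x$. Since $q\ge-1$,

$$0\le\vartheta\le\sum_{j=0}^{n-1}\int_{q+j}^{q+j+s}\frac{y\,dx}{x^2+y^2}.$$

As $s\le1/2$, the images of these intervals under $x\mapsto|x|$ have disjoint interiors. Their total length is $ns\le1$. Hence

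$$\vartheta\le\int_0^1\frac{y\,dx}{x^2+y^2}=\frac\pi2-\arctan y.$$

The argument of $\nu G_l$ therefore lies in $[0,\pi/2]$. ∎

*Proof of Proposition 3.1 for $d\ge2$.* Since $L\rho(0)>0$, we have $\rho(0)>0$. Take $B=\rho(0)(1+b\cdot z-\gamma|z|^2)_+^a$. Choose $b$ so that $\nabla B(0)=\nabla\rho(0)$. By (F1), we can choose $\gamma>0$ so that $LB=\lambda$ in the ball $\{B>0\}$.

Define $\phi_B$ from $B$ as $\phi$ was defined from $\rho$. By (F1), $\nabla\phi_B$ vanishes in that ball and points radially away from its centre outside. The ball contains the origin, so $z\cdot\nabla\phi_B\ge0$. With $\sigma=\rho-B$ and $h=\phi-\phi_B$,

$$\mathcal B(\rho,\phi)=\mathcal B(B,\phi)+\mathcal B(\rho,\phi_B)+\mathcal B(\sigma,h).$$

The middle term is nonnegative, and so are the other two by Lemmas 3.2 and 3.3. ∎

## 4 Upper bounds on the density

In Sections 4–7 we take $d=1$, so $N=1+\alpha$. A *smooth solution* means a smooth, positive, periodic solution of (FP). The next statement is proved in Section 8.

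**Proposition 4.1.** *There are uniformly bounded smooth solutions $\rho^n$ with*

$$v^n_x\le\frac1{Nt},\qquad|v^n|\le C\big(1+t^{-a/(1+a)}\big).$$

*Their primitives $u^n$ solve $u^n_t+v^nu^n_x=0$ and converge locally uniformly on $[0,\infty)\times\mathbb R$ to $u=\int_{-\infty}^x\rho$. Moreover $v^n(t)\to v(t)$ in $L^1_{\rm loc}$, locally uniformly in $t>0$.*

### 4.1 Particles and gaps

For a smooth solution, define $X(t,m)$ by $u(t,X)=m$. Then $X_t=v(t,X)$ and $X_m=1/\rho(t,X)$. The Aronson–Bénilan estimate says that

$$t\mapsto t^{-1/N}X_m(t,m)\quad\text{is nonincreasing.}\tag{4.1}$$

For the limit solution, a bounded gap is a jump of $X(t,\cdot)$. Its length $g$ is continuous, $t^{-1/N}g$ is nonincreasing, and $g(t)\le g(0)+Ct^{1/(1+a)}$ for $t\le1$. Since $1+a<N$, the condition $g(0)=0$ forces $g\equiv0$. Thus every gap exists on an interval $[0,T)$.

We treat two situations together.

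- **(E)** $\xi=\zeta$ is an interface with mass $m$ on its left, and $0<t<T$. Choose $m_n\downarrow m$ so slowly that $\xi^n=X^n(\cdot,m_n)\to\zeta$ locally uniformly. Set $H(y)=y_+^a$ and $b=a$.
- **(I)** $m\in(0,M)$ carries no gap, and $\xi^n=X^n(\cdot,m)\to\xi$. Set $H=1$ and $b=0$.

From now on $y$ is the position relative to $\xi^n(t)$ for $\rho^n$, and relative to $\xi(t)$ for $\rho$. Define

$$K(t)=\operatorname*{ess\,lim\,sup}_{y\to0,\ H(y)>0}\frac{\rho(t,y)}{H(y)}.$$

By (4.1), between times $t_0$ and $t\ge t_0$, distances grow and densities fall by at most the factor $(t/t_0)^{1/N}$. Consequently

$$\rho^n(t_0)\ge\kappa H\ \text{ for }|y|\le r\quad\Longrightarrow\quad\rho^n(t)\ge\Big(\frac{t_0}t\Big)^{\frac{1+a}N}\kappa H\ \text{ for }|y|\le r'.\tag{4.2}$$

Here $r'>0$ is independent of $n$ and $t$, because the densities are uniformly bounded.

### 4.2 Consequences of the one-sided bound

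Fix a smooth even mollifier $\omega_r$ supported in $(-r,r)$.

**Lemma 4.2.** *If $v_x\le\lambda$ with $\lambda\ge0$, then for every constant $\kappa$,*

$$\operatorname*{osc}_{(x-r,x+r)}v+\left|\mathrm{p.v.}\!\int_{|z|<r}\frac{z\rho(x+z)}{|z|^N}dz\right|\le C_s\lambda r+C_sr\int\frac{|\rho(x+z)-\kappa|}{(r+|z|)^N}dz.$$

*Proof.* Test $|v_x|\le2\lambda-L(\rho-\kappa)$ against a cutoff $\chi_r$ at scale $r$. Since $|L\chi_r|\le Cr(r+|z|)^{-N}$, this bounds the oscillation, and hence also $|v-v*\omega_r|(x)$.

The kernel of $v*\omega_r$ differs from the kernel of $v$ restricted to $\{|z|>r\}$ by an odd function bounded by $Cr(r+|z|)^{-N}$. This bounds the principal value. ∎

**Proposition 4.3.** *In (E) or (I), fix $t_1>0$ and put $K=K(t_1)$.*

*a) $\rho\le C|y|^b$ for $t$ near $t_1$.*

*b) $r^{-b}\rho(t_1,r\,\cdot)\to KH$ in $L^1_{\rm loc}(\mathbb R)$ as $r\to0$.*

*c) For every $\delta>0$, the point $(t_1,0)$ has a neighbourhood $U$ with the following property: on each compact subset of $U\cap\{H>0\}$, $\rho^n\le(K+\delta)H$ for large $n$.*

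*d) In case (E), $\zeta$ is $C^1$ and $\zeta'=v(t,\zeta)$.*

*Proof.* Consider (E). Let $y^a\Pi_r(t,y)$ be the integral term of (F2) for $\rho(t)$. Near $t_1$, the density $\rho$ vanishes on a fixed interval $(-g_0,0)$ and is weakly-* continuous in time. So $\Pi_r$ is continuous for $0\le y\le r/2$. Applying (F2) to $\rho^n$ gives

$$\limsup_n\rho^n(t_n,y_n)\le y^a\big(\Pi_r(t,y)+Cr^a\big)$$

whenever $(t_n,y_n)\to(t,y)$ with $0<y\le r/2$. This proves a), and also $K\le\Pi_r(t_1,0)+Cr^a$. Moreover

$$\Pi_r(t_1,0)=\frac{\sin\pi a}\pi\int_1^\infty\frac{\rho(t_1,rw)}{(rw)^a}\,\frac{dw}{w(w-1)^a}+O(r^a),$$

and the weight is a probability density. By the definition of $K$, $\limsup_{r\to0}\Pi_r(t_1,0)\le K$. This proves c).

The two inequalities together force $\rho(t_1,rw)/(rw)^a\to K$ in $L^1_{\rm loc}(1,\infty)$. Rescaling and using a) gives b). Case (I) is identical, with (F2) applied on $(-r,r)$.

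For d), Lemma 4.2 and a) give $|\dot\xi^n-(v^n*\omega_r)(t,\xi^n)|\le Cr^s+o(1)$ as $n\to\infty$. Thus $\zeta'$ is the locally uniform limit, as $r\to0$, of the continuous functions $(v*\omega_r)(t,\zeta)$. The same bound shows that $v(t,\cdot)$ is continuous at $\zeta$. ∎

## 5 Lower bounds on the density

### 5.1 Filling an interval of particles

Let $Y:[0,1]\to[-1,1]$ be the inverse of the primitive of the Barenblatt profile with mass one and radius one. Then $Y'(m)$ is comparable to $(m(1-m))^{-a/(1+a)}$.

**Lemma 5.1.** *Let a smooth solution satisfy $X(t_0,m_0+\mu)-X(t_0,m_0)\le r$ at some $t_0\ge0$. Then at time $t_0+C_sr^N/\mu$,*

$$X_m\le C_s\frac r\mu\,Y'\Big(\frac{m-m_0}\mu\Big)\qquad\text{for }m_0<m<m_0+\mu.$$

*Proof.* By translation and scaling, take $t_0=m_0=0$, $\mu=1$ and $r=r_s$, a small constant. The unit profile has velocity $\beta x$ on its support, for some $\beta>0$. As long as $R(t)=1+(\beta+1)t\le2$, put

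$$Z=X-R(t)Y,\qquad e(t)=\max_{0\le m_1\le m_2\le1}\big(Z(m_2)-Z(m_1)\big).$$

Then $e$ is Lipschitz and $0\le e(0)\le r_s$. We show that it vanishes in finite time.

*Step 1: Geometry at a maximum.* Suppose $0<e\le1$, and let $(m_1,m_2)$ be a maximizer. Since $Y'=\infty$ at the endpoints, $0<m_1<m_2<1$. On $[0,1]$, maximality gives

$$Z(m)\le Z(m_2)\ \text{ for }m\ge m_1,\qquad Z(m)\ge Z(m_1)\ \text{ for }m\le m_2.\tag{5.1}$$

Write $x_i=X(m_i)$ and $\ell=R(Y(m_2)-Y(m_1))$, so that $x_2-x_1=\ell+e$. With $d_i=|X(m)-x_i|$,

$$v(x_2)-v(x_1)=\frac{c_*}\alpha\,\mathrm{p.v.}\!\int h\,dm,\qquad h=\begin{cases}d_1^{-\alpha}+d_2^{-\alpha},&m_1<m<m_2,\\(d_0+\ell+e)^{-\alpha}-d_0^{-\alpha},&\text{otherwise,}\end{cases}$$

where $d_0=\min(d_1,d_2)$. Principal values in $m$ and in $x$ agree because $\alpha<2$.

Define $\bar d_i$ and $\bar h$ in the same way for $RY$, with $\ell$ in place of $\ell+e$. Then $\frac{c_*}\alpha\,\mathrm{p.v.}\int_0^1\bar h=\beta R^{-N}\ell$.

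*Step 2: Comparison.* Outside $[0,1]$ we have $h\le0$. On $(m_1,m_2)$, (5.1) gives $d_i\ge\bar d_i$, and the two excesses add up to $e$. On the rest of $[0,1]$, it gives $d_0\le\bar d_0$, and $h$ is increasing in $d_0$. In both cases

$$h\le\bar h-\big[D^{-\alpha}-(D+e/2)^{-\alpha}\big],\qquad D=\max(\bar d_1,\bar d_2).$$

The set $\{\bar d_1\le\ell+e\}$ has measure at least $c(\ell+e)^{1+a}$. On it, the bracket is at least $ce(\ell+e)^{-N}$. Since $R'/R-\beta R^{-N}\ge1/2$, for almost every such time

$$e'\le-\frac\ell2-c\,e\,(\ell+e)^{-a}\le-c'e^{1/(1+a)}.$$

For the last inequality, distinguish whether or not $\ell\ge e^{1/(1+a)}$. If $r_s$ is small, $e=0$ when $R=2$. At that time $X_m\le2Y'$. ∎

Applying the lemma to the whole mass shows that every bounded gap closes in finite time. In case (E), apply it to mass intervals starting at $m_n$ and use (4.2). We obtain:

$$\begin{gathered}\text{if }\int_0^r\rho(t_0,y)\,dy=\mu\ \text{ and }\ t_0+C_sr^N/\mu<t_1<T,\\ \text{then }\rho^n\ge\kappa H\text{ near }(t_1,0)\text{ for some }\kappa>0\text{ and all large }n.\end{gathered}\tag{5.2}$$

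### 5.2 From positivity to the exact profile

**Lemma 5.2.** *For every $A\ge1$ there are $\eta,\varepsilon>0$ with the following property. Suppose that, in the frame of a particle and for $0\le t\le1/A$, a smooth solution satisfies*

$$v_y\le\varepsilon,\qquad\operatorname*{osc}_{(-1,1)}v\le A,\qquad\rho\ge\kappa H\ \text{ for }|y|\le\frac1\varepsilon,\qquad\int_{-A}^A(\rho-\kappa H)\ge\frac1A,$$

*where $1/A\le\kappa\le A$. Then $\rho(1/A,y)\ge(\kappa+\eta)H(y)$ for $|y|\le1/2$.*

*Proof.* Take $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. For $\kappa/2<\kappa'<\kappa$, set

$$\psi=(\kappa'+A\eta t\chi)\,H\,\mathbf 1_{\{|y|\le1/\varepsilon\}}.$$

Initially $\psi<\rho$. A first contact can occur only where $\chi H>0$. At such a point the equation gives

$$0\le\psi_t+(v-v(0))\psi_y+\psi L\rho.$$

Since $(v-v(0))H'\le\varepsilon yH'\le\varepsilon H$, the first two terms are at most $C(\eta+\varepsilon)H$. Since $LH=0$ on $\{H>0\}$, we have $L\psi\le C(\eta+\varepsilon^a)$ there. Finally $\rho-\psi\ge0$ vanishes at the contact point, so

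$$L\rho\le L\psi-c\int_{-A}^A(\rho-\psi)\le C(\eta+\varepsilon^a)-c'.$$

All constants depend only on $A$ and $s$. For small $\eta$ and $\varepsilon$ this is a contradiction. Let $\kappa'\uparrow\kappa$. ∎

**Proposition 5.3.** *In (E) or (I), suppose that $\rho^n\ge\kappa H$ near $(t_1,0)$ for some $\kappa>0$ and all large $n$. Then the same is true for every $\kappa<K(t_1)$.*

*Proof.* Let $\kappa_*>0$ be the supremum of the admissible constants, and suppose $\kappa_*<K(t_1)$. Consider the rescaled solutions

$$\tilde\rho(\tau,y)=r^{-b}\rho^n(t_1+r^{\alpha-b}\tau,ry),\qquad-2\le\tau\le0,$$

first with $r$ small and then with $n$ large. They satisfy $\tilde v_y\le Cr^{\alpha-b}$. By Proposition 4.3 and Lemma 4.2, $\tilde\rho(\tau,1)$ and $\operatorname{osc}_{(-2,2)}\tilde v$ are bounded independently of $r$. Hence $\int_0^1\tilde\rho\,dy$ is uniformly Lipschitz in $\tau$. At $\tau=0$ it is close to $K(t_1)\int_0^1H$.

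Lemma 5.2 therefore applies on $[-2/A,-1/A]$ for every admissible $\kappa\in(\kappa_*/2,\kappa_*)$, with $A$ independent of $\kappa$ and $r$. It gives the constant $\kappa+\eta$ at a time before $t_1$ and arbitrarily close to it. Take $\kappa>\kappa_*-\eta$. Then (4.2) contradicts the definition of $\kappa_*$. ∎

Combined with Proposition 4.3 c), this says that for every $\delta>0$ there is a neighbourhood $U$ of $(t_1,0)$ such that

$$|\rho^n/H-K(t_1)|\le\delta\quad\text{on each compact subset of }U\cap\{H>0\},\text{ for large }n.\tag{5.3}$$

## 6 Estimates on higher derivatives

Write $v_k=\partial_x^kv$. For $k\ge1$, define

$$S_k\psi(x,z)=k\int_0^1(1-\tau)^{k-1}\psi(x+\tau z)\,d\tau,$$

$$\mathcal A_k\psi(x)=c_*\binom{k+\alpha}k\,\mathrm{p.v.}\!\int\big(S_k\psi(x,z)-\psi(x)\big)\frac{\rho(x+z)}{|z|^N}\,dz.$$

Since $S_k$ is an average, $\mathcal A_k$ satisfies the maximum principle. By Taylor's formula,

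$$S_kV^{(k)}=\frac{k!}{z^k}\Big(V(x+z)-\sum_{j<k}V^{(j)}(x)\frac{z^j}{j!}\Big).\tag{6.1}$$

We use (6.1) as the definition when $V$ is smooth only near $x$.

**Lemma 6.1.** *If $\rho$ and $V$ are smooth near $x$, and the integrals converge away from $x$, then*

$$-L\partial^k(\rho V)=\mathcal A_kV^{(k)}-\sum_{j=0}^k\binom{k+\alpha}jV^{(j)}\,\partial^{k-j}L\rho\quad\text{at }x.\tag{6.2}$$

*In particular, a solution of (FP) satisfies, wherever it is smooth,*

$$(\partial_t+v\partial_x)v_k=\mathcal A_kv_k-\sum_{j=1}^k\binom{k+\alpha}jv_jv_{k+1-j}.\tag{6.3}$$

*Proof.* Take $x=0$ and expand $V$ to order $k$. Differentiating the symbol $|\xi|^\alpha(i\xi)^k$ gives

$$L\partial^k(z^j\rho)(0)=j!\binom{k+\alpha}j\partial^{k-j}L\rho(0).$$

This accounts for the polynomial part. For the remainder, which is $O(z^{k+1})$, integrate by parts $k$ times on $\{|z|>r\}$. The leading boundary terms at $\pm r$ cancel, and the others are $O(r^{2-\alpha})$. The result is $\mathcal A_kV^{(k)}$. Finally, (6.3) follows from $\partial_tv=-L(\rho v)$. ∎

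### 6.1 Interior estimates

Let $Q_\varrho=[-\varrho,0]\times[-\varrho,\varrho]$.

**Lemma 6.2.** *There is $\delta_0=\delta_0(s)>0$ with the following property. In a frame $y=x-\xi(t)$, let a smooth solution satisfy $|\rho-1|\le\delta_0$ on $Q_1$ and, for $-1\le t\le0$,*

$$v_y\le1,\qquad\int\frac{\rho\,dy}{(1+|y|)^N}\le A,\qquad|v(t,0)-\xi'|\le A.$$

*Then $|v_k|\le C(k,s,A)$ on $Q_{1/2}$ for every $k\ge1$.*

*Proof.* Lemma 4.2 gives $|v-\xi'|\le C(1+|y|)$. We argue by induction on $k$, on a decreasing sequence of cylinders. Suppose that $v_1,\dots,v_{k-1}$ are bounded on $Q_\varrho$, where $\varrho>1/2$. Put $\eta=(\varrho+t)(\varrho^2-y^2)$ and $\beta=2(k+3)/\alpha$.

At a maximum of $\eta^\beta|v_k|$, write $\eta=\eta_0$ and $\pm v_k=W$. Suppose that $W\eta_0^\beta$ is large. For $k=1$ the sign is then negative. The function $\psi=W\eta_0^\beta\eta^{-\beta}$ touches $\pm v_k$ from above, so in the original frame

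$$\pm(\partial_t+v\partial_x)v_k\ge-CW/\eta_0.$$

We split $\pm\mathcal A_kv_k$ at $|z|=r_0=\eta_0/4$.

*The far part.* By (6.1), $|S_kv_k|\le C\eta_0^{-k}$ for $|z|>r_0$. This part is thus at most $CW\eta_0^{-k-3}$.

*The near part for $\psi$.* We have $S_k\psi-\psi=\psi_yz/(k+1)+O(W\eta_0^{-2}z^2)$. By Lemma 4.2, this contributes at most $CW\eta_0^{-3}$.

*The damping.* What remains is a negative multiple of

$$\mathcal D=\int_{|z|<r_0}S_k(\psi\mp v_k)\,\frac{\rho(y+z)}{|z|^N}\,dz,$$

whose integrand is nonnegative. For $|z|<r_0$ we have $S_k\psi\ge(2/3)^\beta W$. Lemma 4.2 with $\kappa=1$, and the bound on $v_{k-1}$, give respectively

$$|S_1v_1|\le C_s\delta_0|z|^{-\alpha}+C\eta_0^{-3},\qquad|S_kv_k|\le\frac C{|z|}\quad(k\ge2).$$

Choose $r_1$ so that $r_1^\alpha=C_s'\delta_0/W$ if $k=1$, and $r_1=C'/W$ if $k\ge2$. Then $2r_1<r_0$, and $S_k(\psi\mp v_k)\ge cW$ on $r_1<|z|<2r_1$. Hence $\mathcal D\ge cWr_1^{-\alpha}$.

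Inserting these bounds in (6.3) yields

$$\Big(\frac{c_s}{\delta_0}-N\Big)W^2\le CW\eta_0^{-4}\quad(k=1),\qquad W^{1+\alpha}\le CW\eta_0^{-k-3}\quad(k\ge2).$$

For small $\delta_0$, both inequalities bound $W\eta_0^\beta$. ∎

### 6.2 Estimates up to the interface

**Proposition 6.3.** *In case (E), suppose that $K>0$ and that (5.3) holds at every time of an open interval. Then every $v_k$ is bounded for small $y>0$, locally uniformly in time on that interval.*

*Proof. Step 1: Scale-invariant bounds.* Work on a compact time interval. Near a point $y_0>0$, apply Lemma 6.2 to $\rho^n$. Use a fixed small multiple $r$ of $y_0$ as length scale, $Ky_0^a$ as density scale, and $r^\alpha/(Ky_0^a)$ as time scale. The hypotheses follow from (5.3), Proposition 4.3 a) and Lemma 4.2. In the limit, for some $r_0>0$,

$$|v_k|\le C_ky^{s-k}\qquad\text{for }0<y<2r_0.\tag{6.4}$$

Interior regularity for $L\rho=v_1$, together with (5.3), shows that

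$$r^{-a}\rho(t,r\,\cdot)\to K(t)H\quad\text{in }C^\infty_{\rm loc}(0,\infty),\text{ uniformly in }t.\tag{6.5}$$

Since $LH=0$ on $(0,\infty)$ and $\rho\le C|y|^a$, we get $v_1=o(y^{-a})$. Hence $v-\zeta'=o(y^s)$. The product $\rho v$ is weakly continuous in time, so $\partial_tv_k=-L\partial^k(\rho v)$ is continuous for $0<y<2r_0$. Thus (6.3) holds classically there.

*Step 2: Barriers.* For the density $H$, homogeneity gives $\mathcal A_ky^{-\theta}=\Lambda_k(\theta)y^{-\theta-a}$ for $0\le\theta\le k+1$. The function $\Lambda_k$ is strictly convex, because $\theta\mapsto(1+\tau z)^{-\theta}$ is. Clearly $\Lambda_k(0)=0$.

Also $\Lambda_k(k+1)=0$. Indeed, apply (6.2) with $\rho=H$ and $V=1/y$, and use $Ly_+^a=Ly_+^{a-1}=0$ on $(0,\infty)$. Therefore $\Lambda_k<0$ on $(0,k+1)$.

Return to the actual density. Let $\mathcal A_k'$ be $\mathcal A_k$ with the integration restricted to $0<y+z<r_0$, and set

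$$\mathcal P=\partial_t+(v-\zeta')\partial_y-\mathcal A_k'.$$

By (6.5) and dominated convergence, $\mathcal A_k'y^{-\theta}=(K\Lambda_k(\theta)+o(1))y^{-\theta-a}$ as $y\to0$. So, for each $0<\theta\le k$,

$$\mathcal Py^{-\theta}\ge cy^{-\theta-a}\qquad\text{for small }y.\tag{6.6}$$

*Step 3: Iteration.* We prove by induction on $k$ that $v_k=O(y^{-\theta})$ for every $\theta>0$, locally in time. Suppose this holds for the lower derivatives. Suppose also that $v_k=O(y^{-\theta})$ on $[t_0,t_1]$ for one $\theta\in(0,k)$. By (6.4), we can start from $\theta=k-s$.

Since $\rho$ vanishes on a fixed interval to the left, (6.1) gives $|(\mathcal A_k-\mathcal A_k')v_k|\le C(1+\sum_{j=1}^k|v_j|)$ for small $y$. By (6.3), the function $Z=(t-t_0)v_k$ satisfies

$$\mathcal PZ=o(y^{-a})Z+O(y^{-\theta}).$$

Set $\theta'=\max(\theta-a,\theta/2)$ and $\psi=C'y^{-\theta'}+\varepsilon y^{-k}$. By (6.6), we can choose $y_0$ small and then $C'$ large, independently of $\varepsilon>0$, so that:

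- $\psi>|Z|$ on $[y_0,r_0]$;
- $\mathcal P\psi>|\mathcal PZ|$ at every point of $(0,y_0)$ where $|Z|=\psi$.

Moreover $\psi>|Z|$ at $t=t_0$ and near $y=0$. A first contact would contradict the maximum principle for $\mathcal A_k'$. Letting $\varepsilon\to0$ gives $v_k=O(y^{-\theta'})$ for $t>t_0$. Finitely many repetitions reach any positive exponent.

In particular every $v_{k+1}$ is integrable at $y=0$, so every $v_k$ is bounded. ∎

## 7 Proof of the free boundary theorems

*Proof of Theorem 1.2.* Part i) is Proposition 4.3 a) and d). Let $t_*=\inf\{t\in(0,T):K(t)>0\}$, with $t_*=T$ if this set is empty. If ii) failed, (5.2) would give $K>0$ before $t_*$.

If $K(t_0)>0$, Proposition 4.3 b) gives $\int_0^r\rho(t_0)\ge cr^{1+a}$ for small $r$. Then (5.2) applies at every $t_1\in(t_0,T)$. Hence $K>0$ and (5.3) hold throughout $(t_*,T)$. By Proposition 6.3, locally in time, $v$ is continuous with values in $C^\infty[0,r_0]$.

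Take a smooth cutoff $\chi$ equal to one near $y=0$ and supported in $(-g_0,r_0)$, where $(-g_0,0)$ lies in the gap. Then

$$L(\chi\rho)=v_1-L((1-\chi)\rho)$$

is continuous in time with values in $C^\infty[0,r_0]$. By (6.5), $|\rho_y|\le Cy^{a-1}$, so $\chi\rho\in H^a$. Fact (F3) gives the claim on $\Theta$, with $\Theta(t,0)=K(t)>0$.

Applying (F3) to $\chi\rho v$ shows that $\partial_tv=-L(\rho v)$ is continuous up to the interface. Hence $\zeta'=v(t,\zeta)$ is $C^1$. ∎

*Proof of Theorem 1.3 i).* Theorem 1.2 ii) at $t=0$ gives $t_*=0$ for both interfaces. There are no bounded gaps. Fix an interior particle and $t_1>0$. By hypothesis, the particle lies initially inside an interval with $C_sr^N/\mu<t_1$. Lemma 5.1 and (4.2) then give the assumption of Proposition 5.3 in case (I). By (5.3) and Lemma 6.2, all the $v_k$ are bounded near that particle.

Put $\ell=\zeta_+-\zeta_-$ and use the variable $y=(x-\zeta_-)/\ell\in[0,1]$. We have shown that $v\in C^0_t(C^\infty[0,1])$. In this variable,

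$$L\rho=\ell^{\alpha-1}v_y,\qquad\partial_tv=\frac{\zeta_-'+\ell'y}\ell\,v_y-\ell^{-\alpha}L(\rho v),\qquad\zeta_-'=v(t,0),\quad\zeta_+'=v(t,1).$$

If $v\in C^j_t(C^\infty)$, then $\zeta_\pm\in C^{j+1}$, and $\rho/(y(1-y))^a\in C^j_t(C^\infty)$ by (F3). The second equation and (F3) give $v\in C^{j+1}_t(C^\infty)$. Induction concludes the proof. ∎

*Proof of Theorem 1.3 ii).* Suppose that $\|\rho(t)\|_{C^a}$ stays bounded as $t\uparrow T$. Then $K$ is bounded. By (4.2) and (5.3), $t^{(1+a)/N}K$ is nondecreasing on $(t_*,T)$. So $K(t)\to K_T\in(0,\infty)$.

For every $\kappa<K_T$, the same two facts give $\rho^n\ge\kappa H$ in a fixed neighbourhood of $y=0$, for all times close to $T$ and large $n$. A positive bound of this type also holds at the other endpoint of the gap.

Lemma 4.2 gives $|g'|\le Cg^s$. Take $t_0$ close to $T$ and put $r=g(t_0)$. Then $T-t_0\ge cr^a$, and $g\le2r$ on $[t_0,T]$ by (4.1). Rescale as in Proposition 5.3, with time origin $t_0$. The fluid across the gap contributes a fixed positive mass to $(-3,0)$, where $H=0$.

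Lemma 5.2 therefore applies with $A$ independent of $r$ and of $\kappa\in(K_T/2,K_T)$. It gives $K\ge\kappa+\eta$ at some time in $(t_0,T)$. Taking $\kappa>K_T-\eta$ and letting $t_0\uparrow T$ yields a contradiction. ∎

## 8 Justification of the approximations

For the smooth solutions below, $\lambda(t)=\max L\rho$ is attained and locally Lipschitz. Propositions 2.1 and 3.1 give $\lambda'\le-\frac Nd\lambda^2$ almost everywhere on $\{\lambda>0\}$. Hence

$$L\rho\le\frac d{Nt}.\tag{8.1}$$

*Proof of Proposition 4.1 and Theorem 1.1 i).* Mollify $\rho_0$ at scale $1/n$, periodize it with period $n$, and add $n^{-2}$. Smooth positive periodic data have global smooth positive solutions for every $\alpha\in(0,2)$ [14, 21]. Indeed, (FP) is the invariant case $v_x=L\rho$ of the Euler alignment system studied there. These solutions $\rho^n$ satisfy (8.1), and they are uniformly bounded by the maximum principle.

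The periodized kernel of $v^n*\omega_r$ is bounded by $C(r+|z|)^{-\alpha}$ on a period. The bounds on mass and density give $|v^n*\omega_r|\le Cr^{-a}$ for $r\le1$. By (8.1), $v^n(x)$ is bounded above by an average on its left plus $Cr/t$, and below by an average on its right minus $Cr/t$. Thus $|v^n|\le C(r^{-a}+r/t)$, and optimizing in $r$ gives the stated bound.

The primitives are therefore equicontinuous, and along a subsequence they converge locally uniformly to some $u$. The speed bound is integrable at $t=0$, so $u_x$ has compact support and mass $M$. Mass at distance larger than $R$ contributes $O(R^{-\alpha})$ to $v^n$. Hence $v^n\to v$ in distributions, and in $L^1_{\rm loc}$ because (8.1) bounds its local variation.

By stability of viscosity solutions, $u$ solves $u_t+|u_x|Lu=0$. This equation has a unique bounded viscosity solution for bounded uniformly continuous data [6]. So $u_x=\rho$, and (8.1) passes to the limit. ∎

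*Proof of Theorem 1.1 ii).* Solve $\partial_t\rho+\operatorname{div}(\rho v)=\varepsilon\Delta\rho$ with mollified data. The local smooth solution is nonnegative, preserves mass, and obeys the maximum principle. Since $0<s<1/2$, the product estimate

$$\|\rho v\|_{H^k}\le C\|\rho\|_{L^\infty}\|\rho\|_{H^{k+1-2s}}$$

lets the viscosity absorb the nonlinearity in every $H^k$ energy estimate. The solution is thus global and satisfies (8.1).

It follows that $\|\rho\|_{\dot H^a}^2=\int\rho L\rho\le dM/(Nt)$, and so $\|v\|_{L^2}\le C(1+t^{-1/2})$. By the Aubin–Lions lemma, the densities converge strongly in $L^2_{\rm loc}$ along subsequences as $\varepsilon\to0$. The velocities converge weakly. The limits are weak solutions of (FP) with datum $\rho_0$; these are the vanishing viscosity solutions. Inequality (8.1) is linear in $\rho$ and passes to each of them. ∎
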